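\documentclass[reqno,10pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\epsilon}
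\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\allowdisplaybreaks

\begin{document}

\title[Stable big bang formation for perfect fluids]{Stable big bang formation for the Einstein--Euler system: the sharp condition on the equation of state}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35Q76, 83C75, 83F05}
\keywords{Einstein--Euler system, big bang singularity, equation of state, isotropization, nonlinear stability}

\begin{abstract}
A perfect fluid is expected to produce an oscillatory big bang when it is soft, a Kasner-like one when it is stiff, and an isotropic one when it is ultrastiff. For smooth solutions without symmetry and without an additional scalar field, stable singularity formation has been known only for the equation of state $p=\rho$.

We treat general barotropic fluids with vorticity and show that the threshold is determined by $b=\liminf_{n\to\infty}\rho(n)/n^2$, where $n$ is the particle density. (1) If $b>0$, an open class of large long-wavelength data on every closed oriented three-manifold forms a big bang with curvature blow-up. If $b=\infty$, the anisotropy of the data is unrestricted and the solutions isotropize. (2) The flat Friedmann big bang is stable if and only if $b>0$, and asymptotically stable if and only if $b=\infty$. The results cover Zel'dovich's equation of state, whose sound speed is smaller than that of light, and all ultrastiff fluids $p=w\rho$, $w>1$.
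\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The problem}
The Einstein--Euler system for a Lorentzian metric $\bg$ in four dimensions, a unit timelike velocity $\bu$ and a particle density $n>0$ reads
\begin{equation}\label{ee}
\left\{\begin{array}{l}
\Ric(\bg)=(\rho+p)\,\bu\otimes\bu+\frac12(\rho-p)\,\bg,\\[1mm]
\dv(n\bu)=0,\qquad (\rho+p)\,\bD_{\bu}\bu+\bD p+\bu(p)\,\bu=0 .
\end{array}\right.
\end{equation}
Here $\bD$ is the connection of $\bg$. The energy density is a given smooth function $\rho=\rho(n)>0$, the pressure is $p=n\rho'(n)-\rho$, and the sound speed $c$ is defined by $c^2=dp/d\rho$. Our standing assumptions on the equation of state are
\begin{equation}\label{eos}
p\geq0,\qquad c^2>0,\qquad \inf_{n\geq1}c^2>0,\qquad \sup_{n\geq1}|(n\pa_n)^jc^2|<\infty\quad(j\geq0).
\end{equation}
Both $c\leq1$ and $c>1$ are allowed, and $c$ need not have a limit as $n\to\infty$.

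We prescribe data on a closed oriented three-manifold $M$ and solve towards the past. Let $e_0$ be the past unit normal, $g$ the induced metric, and $k(X,Y)=-\bg(\bD_Xe_0,Y)$. Put $\theta=\tr k$ and $\sigma=k-\frac13\theta g$, so that $\theta>0$ in an expanding universe. Since \eqref{ee} is unchanged by $\bu\mapsto-\bu$, we may write $\bu=\Gamma e_0+u$ with $u$ tangent to $M$ and $\Gamma=\sqrt{1+|u|^2}$. By \emph{data} we always mean a smooth solution $(g,k,n,u)$ of the constraints
\begin{equation}\label{con}
R_g-|k|^2+\theta^2=2\rho+2(\rho+p)|u|^2,\qquad \dv k-d\theta=(\rho+p)\Gamma u .
\end{equation}

If $\theta>0$, Hawking's theorem shows that the development is past incomplete. It does not say whether the density and the curvature blow up, or whether the singularity resembles that of a Friedmann solution. We answer these questions for open sets of data in terms of the number
\begin{equation}\label{b-def}
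b=\liminf_{n\to\infty}\frac{\rho(n)}{n^2}\in[0,\infty].
\end{equation}
For $\rho=n^{1+w}$, that is $p=w\rho$, one has $b=0$, $1$ or $\infty$ according as $w<1$, $w=1$ or $w>1$. For the polytropes $p=an^\nu$, $\rho=n+p/(\nu-1)$, one has $b>0$ exactly when $\nu\geq2$. The case $\nu=2$ is Zel'dovich's model of dense baryonic matter \cite{Ze}, and it satisfies $c<1$ at every density. If $p\leq\rho$, the identity $d\log(\rho/n^2)=-\frac{\rho-p}{\rho(\rho+p)}\,d\rho$ shows that
\begin{equation*}
b>0\quad\Longleftrightarrow\quad\int^\infty\frac{\rho-p}{\rho^2}\,{\rm d}\rho<\infty .
\end{equation*}
This is stronger than $c\to1$, as the example $\rho=n^2/\log n$ for large $n$ shows.

\subsection{Main results}
We say that data \emph{form a big bang} if they generate a smooth solution of \eqref{ee} on $[0,\infty)\times M$, with $\bg=-N^2d\tau^2+g(\tau)$ and $\tau$ increasing to the past, such that
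\begin{equation}\label{bb}
c|u|<\Gamma,\qquad\int_0^\infty\sup_MN\,{\rm d}\tau<\infty,\qquad \lim_{\tau\to\infty}\inf_M\rho=\infty .
\end{equation}
The first condition says that the slices are spacelike for the sound cones as well. By the other two, every past inextendible causal curve has finite length, and the invariant $\Ric(\bg)_{\mu\nu}\Ric(\bg)^{\mu\nu}=\rho^2+3p^2$ tends to infinity along it. In particular the spacetime has no $C^2$ extension to the past.

The deviation from a Friedmann solution is measured by the gauge independent ratio
\begin{equation*}
\CW=\rho^{-1}|{\rm Weyl}(\bg)|,
\end{equation*}
where the norm is that of the Riemannian metric $\bg+2\bu\otimes\bu$. For a symmetric $3\times3$ matrix $P$ with eigenvalues $P_1\leq P_2\leq P_3$ we set
\begin{equation*}
q(P)=(P_2-P_1)(P_3-P_1).
\end{equation*}
This function is continuous, positively homogeneous of degree two, and depends only on the trace-free part of $P$.

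Since $M$ is parallelizable, we can fix a smooth frame $X_1,X_2,X_3$. We write $\na=(X_1,X_2,X_3)$ and define the norms $H^m$ and $C^m$ by means of this frame. Given data, choose a $g$-orthonormal frame $e_I=e_I^iX_i$, and let $\gamma_{IJB}=\bg(\bD_{e_I}e_J,e_B)$. We identify $e$ with the matrix $(e_I^i)$, and $k,\sigma,u$ with their components in the frame $e_I$. Define
\begin{align*}
\CL_m&=\big\|\rho^{-1/2}\big(e,k,\gamma,e_I\log\rho\big)\big\|_{H^m}+\|u\|_{H^m}+\|\na\log n\|_{H^{m-1}}+\|\sigma/n\|_{C^1},\\
\CS&=\|e/n\|_{C^1}+\|\gamma/n\|_{C^0}.
\end{align*}
The first quantity may be large. Smallness of the second is a long-wavelength condition.

\begin{theorem}\label{thm1}
Assume \eqref{eos} and $b>0$. Let $0\leq b_0<b$ and $L_0\geq1$. There is an integer $m$, and for each $L\geq1$ there is $\eps_0>0$, such that all data with
\begin{equation}\label{hyp}
\theta>0,\quad\log n\geq-L_0,\quad|\sigma|\leq L_0n,\quad q(k)\leq b_0n^2,\quad\CL_m\leq L,\quad\CS\leq\eps_0
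\end{equation}
form a big bang. Moreover, there are constants $C,\la>0$ and a trace-free symmetric matrix $S_\infty\in C^1(M)$ such that, in the Fermi propagated frame,
\begin{gather}
n\geq C^{-1}e^{\tau},\qquad |u|+\Big|\frac\sigma n-S_\infty\Big|\leq Ce^{-\la\tau},\qquad\CW\leq\frac{Cn}{\sqrt\rho},\label{as1}\\
\Big|\frac k\theta-\frac13\Id-\Big(\frac32|S_\infty|^2+\frac{3\rho}{n^2}\Big)^{-1/2}S_\infty\Big|\leq Ce^{-\la\tau},\label{as2}
\end{gather}
and $k/\theta\geq C^{-1}\Id$ for large $\tau$. If $\int^\infty\rho^{-1/2}{\rm d}n<\infty$, then $n^{2/3}g(\tau)$ converges uniformly to a continuous Riemannian metric on $M$.
\end{theorem}

The next two remarks describe the singularity and show that admissible data are plentiful.

\begin{remark}
If $\rho/n^2\to b\in(0,\infty)$, which is the case when $b>0$ and $p\leq\rho$, then by \eqref{as2} the eigenvalues of $k/\theta$ converge to positive Kasner exponents. If $b=\infty$, then $k/\theta\to\frac13\Id$ and $\CW\to0$ uniformly. In that case the condition on $q(k)$ is no restriction, because $b_0$ is arbitrary. The last assertion of the theorem applies to $p=w\rho$ for every $w>1$.
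\end{remark}

\begin{remark}
Let $\hat g$ be any metric on $M$, and let $P$ be any smooth $\hat g$-symmetric endomorphism with $\tr P>|P|$. By \eqref{eos}, $\rho$ is a diffeomorphism of $(0,\infty)$, so we can define $\hat n$ by $2\rho(\hat n)=(\tr P)^2-|P|^2$. Suppose that $q(P)<b\,\hat n^2$ on $M$, and put $g=\Lambda^2\hat g$, $k=g(P\cdot,\cdot)$. Then \eqref{con} is an algebraic system for $(n,u_I)$. For large $\Lambda$ the implicit function theorem gives a solution with $(n-\hat n,u_I)=O(\Lambda^{-1})$ in every $C^j$. Thus $\CL_m=O(1)$ and $\CS=O(\Lambda^{-1})$. Theorem \ref{thm1} therefore applies to these data for large $\Lambda$, and to all data close to them in $H^{m+1}$.
\end{remark}

Our second theorem shows that the hypothesis on $b$ is sharp. In it, $M$ is a closed oriented space of constant curvature, and the homogeneous data have $\theta>0$. They need not be close to the singularity.

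\begin{theorem}\label{thm2}
Assume \eqref{eos}, and fix Friedmann data on $M$.
\begin{itemize}
\item[(i)] If $b>0$, there is an integer $m$ with the following property. For each $\delta>0$, all data sufficiently close in $H^{m+1}$ to the Friedmann data form a big bang, obey the conclusions of Theorem \ref{thm1}, and satisfy $\CW\leq\delta$ on $[0,\infty)\times M$. If $b=\infty$, then in addition $\sup_M\CW\to0$ as $\tau\to\infty$.
\item[(ii)] Let $M=\T^3$ be flat. If $b<\infty$, there are data arbitrarily close in $C^\infty$ to the Friedmann data for which $\limsup\CW>0$ at the singularity. If $b=0$, these data have $\limsup\CW=\infty$.
\item[(iii)] If $b>0$, any translation invariant (Bianchi I) data on $\T^3$ with $q(k)<b\,n^2$ have a neighborhood, in $H^{m+1}$ for some $m$, in which all data obey the conclusions of Theorem \ref{thm1}.
\end{itemize}
\end{theorem}

\begin{remark}
For $p=\rho$, identity \eqref{key} below shows that the condition in (iii) means $k>0$. This is the full subcritical Kasner range, now with vorticity. Part (ii) is an elementary Bianchi I computation. We make no claim about the generic behavior, presumably oscillatory, when $b=0$.
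\end{remark}

\subsection{Related works}
Belinskii, Khalatnikov and Lifshitz \cite{BKL} argued that generic cosmological singularities oscillate. Belinskii--Khalatnikov \cite{BK} and Barrow \cite{Ba} observed that a scalar field or a stiff fluid should suppress the oscillations. For Bianchi IX solutions with $p=w\rho$, Ringstr\"om \cite{Ri} proved both statements. Isotropization for $w>1$ was proposed by Erickson, Wesley, Steinhardt and Turok \cite{EWST} as a no-hair principle for contracting universes; see \cite{Li} for homogeneous models.

Without symmetry, Andersson--Rendall \cite{AR} for $w=1$ and Heinzle--Sandin \cite{HS} for $w>1$ constructed analytic solutions from data prescribed at the singularity. These families have the expected number of free functions, but the constructions do not give open sets of Cauchy data. The expectation that isotropic singularities are generic for ultrastiff fluids is stated in \cite{HS}. Theorems \ref{thm1} and \ref{thm2} confirm it for smooth long-wavelength data and near the Friedmann solutions.

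The first proof of stable big bang formation is due to Rodnianski and Speck \cite{RS}. It covers perturbations of the flat Friedmann solution with a scalar field or with $p=\rho$. For a scalar field, which corresponds to an irrotational stiff fluid, Fournodavlos--Rodnianski--Speck \cite{FRS} reached the whole subcritical range, and Oude Groeniger--Petersen--Ringstr\"om \cite{OPR} removed the closeness to a background solution. Localized versions were obtained in \cite{BOZ,FG}. Beyer, Garfinkle, Isenberg and Oliynyk \cite{BGIO} proved stability and isotropization near the flat Friedmann solution for a scalar field with a steep negative exponential potential. Fluids with $c<1$ have been studied in the presence of a scalar field that controls the singularity \cite{BO}, and on prescribed backgrounds \cite{Be}. As far as we know, $p=\rho$ is the only equation of state for which stable big bang formation had been established for \eqref{ee} itself.

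\subsection{Strategies of the proof}
The proof rests on four points.
\begin{itemize}
\item \underline{A lapse adapted to the fluid.} We take $N=\rho(e^\chi)^{-1/2}$, where $\chi$ is the logarithmic compression of the volume element. This is a slicing of Bona--Mass\'o type \cite{BMSS}, with gauge speed determined by the equation of state. We combine it with the Fermi propagated frame of \cite{FRS}, and add constraints to obtain a symmetric hyperbolic system, as is done for other slicings in \cite{BOZ,FG}. The equation of state then enters the system only through bounded coefficients.

\item \underline{Weights depending on the number of derivatives.} Each spatial derivative carries a factor $e^{-\la\tau}$ in the energy. Time weights of this kind are used for a kinetic equation in \cite{CLY}. Here they make all commutators integrable in time, so the energy grows at a rate independent of its order. As in \cite{FRS,OPR}, interpolation then controls the derivatives lost in the pointwise estimates.

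\item \underline{Almost conserved quantities.} Up to integrable errors, $\sigma/n$ is constant in time, and the Hamiltonian constraint reduces the remaining dynamics to one autonomous equation for $\chi$ at each point. This yields gradient bounds that grow only linearly, although there is no background solution and $\rho/n^2$ may oscillate. The velocity $u$ is read off from the momentum constraint.

\item \underline{The role of $b$.} If $k_1$ is the smallest eigenvalue of $k$, then
\begin{equation}\label{key}
\tfrac12(\theta^2-|k|^2)-q(k)=k_1(2\theta-3k_1).
\end{equation}
The first term on the left is approximately $\rho$, while the second is approximately a constant multiple of $n^2$. Hence $q(k)<b\,n^2$ forces $k_1>0$ at high density, and this makes the spatial derivative terms decay.
\end{itemize}

\noindent{\it Notations.} Frame indices range over $1,2,3$ and are summed when repeated. Parentheses around indices denote symmetrization, and ${\rm TF}$ denotes the trace-free part. For a word $\alpha=(i_1,\dots,i_j)$ we write $|\alpha|=j$ and $X^\alpha=X_{i_1}\cdots X_{i_j}$. Integrals over $M$ and $\dv X_i$ refer to a fixed volume form. Constants $C_0$ depend only on $M$, the frame $X_i$, the equation of state, $b_0$ and $L_0$. Constants $C$ may also depend on $m$, on $L$ and on the number $D$ in \eqref{aps2}. No constant depends on $\eps$ or on the length of the time interval.

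Theorem \ref{thm1} is proved in Section \ref{sec-bb} and Theorem \ref{thm2} in Section \ref{sec-fr}. Appendix \ref{ad} contains the derivation of the reduced equations and some auxiliary inequalities.

\section{Big bang formation for the Einstein--Euler system}\label{sec-bb}
Throughout this section $b>0$. Regard $w=p/\rho$ and $c$ as functions of $s=\log n$, and put
\begin{equation*}
\varrho(s)=\rho(e^s),\qquad f(s)=\tfrac12(\log\varrho)'(s)=\tfrac12(1+w(s)),\qquad Z(s)=e^{-s}\varrho(s)^{1/2}.
\end{equation*}
Then $Z'=(f-1)Z$ and $b=\liminf_{s\to\infty}Z^2$. We impose the gauge
\begin{equation}\label{gauge}
\bg=-N^2d\tau^2+g,\qquad N=\varrho(\chi)^{-1/2},\qquad\pa_\tau\chi=N\theta,\qquad\pa_\tau e_I=Nk_{IJ}e_J ,
\end{equation}
in which the initial values of the function $\chi$ and of the orthonormal frame are free. The last equation is Fermi propagation along $e_0=N^{-1}\pa_\tau$. \emph{From now on $f$ and $Z$ are evaluated at $\chi$, whereas $w$ and $c$ are evaluated at $\log n$.} Introduce
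\begin{gather*}
E_I=Ne_I,\qquad K=Nk,\qquad\Theta=N\theta,\qquad\Sigma=N\sigma,\qquad G=N\gamma,\\
A_I=E_I\log N=-fE_I\chi,\qquad Y_J=G_{CJC}+A_J,\qquad r=\log n-\chi,
\end{gather*}
together with
\begin{equation*}
\mu(\chi,r)=\frac{\varrho(\chi+r)}{\varrho(\chi)}=N^2\rho,\qquad S=Z\Sigma=e^{-\chi}\sigma,\qquad
\CH=\frac{\Theta^2-|K|^2}2=\frac{\Theta^2}3-\frac{|S|^2}{2Z^2}.
\end{equation*}
Let $\la>0$ be the number fixed in \eqref{la} below, and put $\tilde E=e^{\la\tau}E$. By Lemma \ref{lem-red}, the unknown $U=(\chi,\tilde E,K,G,Y,r,u)$ satisfies a system
\begin{equation}\label{sys}
\pa_\tau U+e^{-\la\tau}\CB^i(U)X_iU=\CF(U),
\end{equation}
which is symmetric hyperbolic in the region $\CO=\{c|u|<\Gamma\}$. This means that there is a positive definite symmetric matrix $\CA(U)$ such that the matrices $\CA\CB^i$ are symmetric.

We consider data whose reduced variables satisfy, at $\tau=0$,
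\begin{equation}\label{id}
\left\{\begin{array}{l}
\Theta>0,\qquad\chi\geq-L_0,\qquad|S|\leq L_0,\qquad q(S)\leq b_0,\\[1mm]
\|\na U\|_{H^{m-1}}+\|K\|_{C^0}+\|S\|_{C^1}\leq L,\\[1mm]
\|ZE\|_{C^1}+\|ZG\|_{C^0}+\|r\|_{C^1}\leq\eps\leq1 .
\end{array}\right.
\end{equation}
Since $ZN=e^{-\chi}$, the choice $\chi=\log n$ at $\tau=0$ turns \eqref{hyp} into \eqref{id}, with $L$ replaced by a fixed multiple of $L$.

Fix $b_0<b_1<b_2<b$. There are $Z_0>0$ and $\chi_1\geq0$ such that $Z\geq Z_0$ on $[-L_0,\infty)$ and $Z^2\geq b_2$ on $[\chi_1,\infty)$. Choose $\eta>0$ so small that
\begin{equation}\label{eta}
\eta\leq\tfrac12\Big(1-\frac{b_1}{b_2}\Big),\qquad\eta\sup_{s\geq-L_0-1}c(s)\leq\tfrac12,
\end{equation}
and that $q(P')\leq b_1$ whenever $|P|\leq L_0$, $q(P)\leq b_0$ and $|P'-P|\leq\eta$. In Subsections \ref{sec-en} and \ref{sec-pt} we consider a smooth solution of \eqref{ee}, \eqref{gauge} on $[0,T)\times M$ that satisfies \eqref{id} and the {\it a priori} assumptions
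\begin{gather}
|\tilde E|+|G|+|Y|+|r|+|u|+|S-S(0)|+|\CH-1|\leq\eta,\label{aps1}\\
\|\na U(\tau)\|_{C^0}\leq De^{\la\tau/2}.\label{aps2}
\end{gather}
The parameters will be chosen in the order $\la$, $m$, $D\geq1$, $\eps$. We first record what the last two terms in \eqref{aps1} imply. Let $K_1\leq K_2\leq K_3$ be the eigenvalues of $K$.

\begin{lemma}\label{lem-alg}
Suppose that the first line of \eqref{id} holds, and that $|S-S(0)|\leq\eta$ and $|\CH-1|\leq\eta$ on $[0,T)\times M$. Put
\begin{equation}\label{la}
R=\Big(\frac92+\frac{3(L_0+1)^2}{2Z_0^2}\Big)^{1/2},\qquad T_c=\chi_1+L_0,\qquad\la=\frac\eta{4R}.
\end{equation}
Then $1\leq\Theta\leq R$, $|K|\leq R$ and $\chi\geq\tau-L_0$ on $[0,T)\times M$, and $K_1\geq2\la$ for $\tau\geq T_c$.
\end{lemma}
\begin{proof}
We have $\Theta^2=3\CH+\frac32Z^{-2}|S|^2\geq\frac32$. Thus $\Theta\geq1$ by continuity, and $\chi\geq\tau-L_0$ because $\pa_\tau\chi=\Theta$. It follows that $Z\geq Z_0$ and $|K|^2\leq\Theta^2\leq R^2$. For $\tau\geq T_c$ we have $q(K)=Z^{-2}q(S)\leq b_1/b_2$. Since $\CH=K_1K_2+K_1K_3+K_2K_3$, expanding $q(K)$ gives \eqref{key} in the form
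\begin{equation*}
2\Theta K_1-3K_1^2=\CH-q(K)\geq1-\eta-b_1/b_2\geq\eta .
\end{equation*}
Hence $K_1\geq\eta/(2R)$.
\end{proof}

Consequently $U$ takes its values in
\begin{equation*}
\CU=\{\chi\geq-L_0,\ |K|\leq R,\ |\tilde E|+|G|+|Y|+|r|+|u|\leq\eta\}.
\end{equation*}
Call a smooth function of $U$ \emph{tame} if it is bounded on $\CU$ together with each of its derivatives. By Lemmas \ref{lem-eos} and \ref{lem-red} and by \eqref{eta}, the coefficients $\CA,\CB^i,\CF$ are tame and $\CA\geq C_0^{-1}$ on $\CU$.

\subsection{Energy estimates}\label{sec-en}
For $m\geq4$ define
\begin{equation*}
\CE(\tau)=\sum_{1\leq|\alpha|\leq m}e^{-2|\alpha|\la\tau}\int_M\langle\CA(U)X^\alpha U,X^\alpha U\rangle .
\end{equation*}

\begin{proposition}\label{pro-en}
There is a constant $C_*$, independent of $m$, $L$ and $D$, such that $\CE(\tau)\leq Ce^{2C_*\tau}$ on $[0,T)$. If $m\geq9+2C_*/\la$, then
\begin{equation}\label{c2}
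\|\na U(\tau)\|_{C^1}\leq Ce^{2\la\tau}.
\end{equation}
\end{proposition}
\begin{proof}
There are three steps.

\noindent\underline{{\it Step 1. Products.}} Let $\Pi$ be a product of $l\geq2$ components of $X^{\alpha_1}U,\dots,X^{\alpha_l}U$, where all $|\alpha_i|\geq1$ and the total order is $J=\sum|\alpha_i|\leq m+1$. As $J-l+1\leq m$, we have $\|\na U\|_{H^{J-l}}\leq Ce^{(J-l+1)\la\tau}\CE^{1/2}$. Thus \eqref{moser} and \eqref{aps2} give
\begin{equation}\label{prod}
e^{-J\la\tau}\|\Pi\|_{L^2}\leq C\big(De^{-\la\tau/2}\big)^{l-1}\CE^{1/2}\leq Ce^{-\la\tau/2}\CE^{1/2}.
\end{equation}

\noindent\underline{{\it Step 2. The energy inequality.}} Let $1\leq j=|\alpha|\leq m$ and $V=X^\alpha U$. By \eqref{sys},
\begin{equation*}
\pa_\tau V+e^{-\la\tau}\CB^iX_iV=\CF'(U)V+R_1-e^{-\la\tau}R_2,
\end{equation*}
where $R_1=X^\alpha(\CF(U))-\CF'(U)V$ and $R_2=[X^\alpha,\CB^iX_i]U$. The term $R_1$ is a sum of products as in Step 1, with tame coefficients and $J=j$. The term $R_2$ is a sum of such products with $J=j+1$, plus $\CB^i[X^\alpha,X_i]U$. The latter contains only derivatives of $U$ of orders $1$ to $j$. Hence, by \eqref{prod},
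\begin{equation}\label{rem}
e^{-j\la\tau}\|R_1-e^{-\la\tau}R_2\|_{L^2}\leq Ce^{-\la\tau/2}\CE^{1/2}.
\end{equation}
Since $\CA\CB^i$ is symmetric, integration by parts yields
\begin{align*}
\frac d{d\tau}\int_M\langle\CA V,V\rangle=&\int_M\big\langle\big(\pa_\tau\CA+2\CA\CF'\big)V,V\big\rangle
+e^{-\la\tau}\int_M\big\langle\big(X_i(\CA\CB^i)+\CA\CB^i\dv X_i\big)V,V\big\rangle\\
&+2\int_M\langle\CA V,R_1-e^{-\la\tau}R_2\rangle .
\end{align*}
Here $\pa_\tau\CA=\CA'(U)\CF(U)-e^{-\la\tau}\CA'(U)\CB^iX_iU$. Choose $C_*>0$ so that
\begin{equation*}
\langle(\CA'\CF+2\CA\CF')V,V\rangle\leq2C_*\langle\CA V,V\rangle\quad\text{for all }U\in\CU\text{ and all }V.
\end{equation*}
This choice does not involve $m$, $L$ or $D$. By \eqref{aps2}, all other matrices in the first line are bounded by $Ce^{-\la\tau/2}$. Multiply by $e^{-2j\la\tau}$, use \eqref{rem}, and sum over $\alpha$. Differentiating the weights produces negative terms, so
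\begin{equation*}
\CE'\leq\big(2C_*+Ce^{-\la\tau/2}\big)\CE .
\end{equation*}
Since $\CE(0)\leq C$, the first assertion follows.

\noindent\underline{{\it Step 3. Interpolation.}} Sobolev's inequality gives $\|\na U\|_{C^{m-3}}\leq Ce^{(C_*+m\la)\tau}$. By \eqref{interp} and \eqref{aps2}, we obtain $\|\na U\|_{C^1}\leq Ce^{\beta\tau}$ with
\begin{equation*}
\beta=\frac\la2+\frac{C_*+m\la}{m-3}=\frac{3\la}2+\frac{C_*+3\la}{m-3}\leq2\la .\qedhere
\end{equation*}
\end{proof}

We now fix an integer $m\geq9+2C_*/\la$. It does not depend on $L$.

\subsection{Pointwise estimates}\label{sec-pt}
Write $W=(G,A,u)$ and $\psi=r+\log\Gamma$. The symbol $\CN$ stands for any finite sum of terms $h(U)E_IU^a$ and $h(U)W^aW^{a'}$, where $h$ is tame and the superscripts label components. The next proposition improves the {\it a priori} assumptions.

\begin{proposition}\label{pro-pt}
There are $D\geq1$ and $\eps_0>0$, depending on $L$, such that for $\eps\leq\eps_0$ the bounds \eqref{aps1} and \eqref{aps2} imply the same bounds with $\eta/2$ and $D/2$. Moreover,
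\begin{gather}
Z\big(|E|+|\na E|+|W|\big)\leq C\eps e^{-7\la\tau/2},\label{dec}\\
\|Z\CN\|_{C^1}+\|\CN\|_{C^1}+\|\pa_\tau S\|_{C^1}+\|\pa_\tau\psi\|_{C^1}\leq C\eps e^{-3\la\tau/2}.\label{err}
\end{gather}
\end{proposition}
\begin{proof}
We proceed in four steps.

\noindent\underline{{\it Step 1. Decay of the frame, the connection and the velocity.}} Let $[e_I,e_J]=\omega_{IJB}e_B$, and put $\hat e_I=e^{-\chi}e_I=ZE_I$ and $\hat\omega=e^{-\chi}\omega$. By \eqref{gauge} and \eqref{om},
\begin{align}
\pa_\tau\hat e_I&=K_{IJ}\hat e_J-\Theta\hat e_I,\label{eh}\\
\pa_\tau\hat\omega_{IJB}&=K_{IC}\hat\omega_{CJB}+K_{JC}\hat\omega_{ICB}-K_{BC}\hat\omega_{IJC}-\Theta\hat\omega_{IJB}+\hat e_IK_{JB}-\hat e_JK_{IB}.\label{oh}
\end{align}
The linear maps acting on $\hat e$ and $\hat\omega$ are symmetric. Diagonalizing $K$ at a given point, we find that their eigenvalues are $K_I-\Theta$ and $K_I+K_J-K_B-\Theta$. In the second case $I\neq J$, because $\hat\omega$ is antisymmetric in $I,J$. Each of these numbers is minus the sum of two eigenvalues of $K$, and so is at most $-2K_1$. By Lemma \ref{lem-alg},
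\begin{equation*}
\exp\Big(-2\int_{\tau'}^\tau K_1\Big)\leq C_0e^{-4\la(\tau-\tau')},\qquad0\leq\tau'\leq\tau<T .
\end{equation*}
Thus \eqref{eh} gives $|\hat e|\leq C_0\eps e^{-4\la\tau}$. The source terms in \eqref{oh}, and in the equation obtained by applying $X_i$ to \eqref{eh}, are bounded by $C_0|\hat e||\na K|\leq C\eps e^{-7\la\tau/2}$. Duhamel's formula yields
\begin{equation*}
|\hat e|+|\na\hat e|+|\hat\omega|\leq C\eps e^{-7\la\tau/2}.
\end{equation*}
By \eqref{koszul}, $|ZG|$ is comparable with $|\hat\omega|$. Furthermore, $ZA_I=-f\hat e_I\chi$ and $Z\na E=\na\hat e-(f-1)\hat e\,\na\chi$, and $|\hat e||\na\chi|\leq C\eps e^{-7\la\tau/2}$. Finally, the momentum constraint \eqref{mom} gives
\begin{equation}\label{u}
|u|\leq C_0\big(|E||\na K|+|K|(|G|+|A|)\big).
\end{equation}
Together these estimates prove \eqref{dec}.

\noindent\underline{{\it Step 2. Almost conserved quantities.}} From the definition of $\CN$ and from $|\na Z|\leq C_0Z|\na\chi|$ we get
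\begin{equation*}
Z|\CN|+Z|\na\CN|+|\na(Z\CN)|\leq C_0Z\big(|E|+|\na E|+|W|\big)\big(1+|\na U|^2+|\na^2U|\big).
\end{equation*}
By \eqref{dec}, \eqref{aps2} and \eqref{c2}, this is at most $C\eps e^{-3\la\tau/2}$. Since $\pa_\tau Z=(f-1)\Theta Z$, the trace-free part of \eqref{rK} reads $\pa_\tau S=Z\CN$. The continuity equation \eqref{cont} reads $\pa_\tau\psi=\CN$. As $Z\geq Z_0$, this proves \eqref{err}. At $\tau=0$ we have $\|\psi\|_{C^1}\leq\eps+C\|u\|_{C^0}\leq C\eps$. Integration in time gives
\begin{equation}\label{cons}
\|S-S(0)\|_{C^1}+\|\psi\|_{C^1}\leq C\eps .
\end{equation}
Next, $\log\Gamma$ is $|u|^2$ times a smooth function of $u$, so $\mu(\chi,r)=\mu(\chi,\psi)+\CN$. The Hamiltonian constraint \eqref{ham} therefore becomes
\begin{equation}\label{H}
\CH=\mu(\chi,\psi)+\CN .
\end{equation}
Since $\mu(\chi,0)=1$, we conclude from \eqref{dec}, \eqref{err}, \eqref{cons} and \eqref{H} that the left side of \eqref{aps1} is at most $C\eps$.

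\noindent\underline{{\it Step 3. The gradients of $\chi$ and $K$.}} Set
\begin{equation*}
\Phi(\chi,S,\psi)=\Big(3\mu(\chi,\psi)+\frac{3|S|^2}{2Z(\chi)^2}\Big)^{1/2}.
\end{equation*}
For $\chi\geq-L_0$, $|S|\leq L_0+1$ and $|\psi|\leq1$, the functions $\Phi$, $1/\Phi$ and the first partial derivatives of $\Phi$ are bounded by $C_0$. By \eqref{H}, $\Theta-\Phi=\CN/(\Theta+\Phi)$. Hence \eqref{err}, \eqref{cons} and \eqref{aps2} imply $\|\Theta-\Phi\|_{C^1}\leq C\eps e^{-\la\tau}$. Using $\pa_\tau\chi=\Theta$ and \eqref{err} once more, we find
\begin{align}
\pa_\tau X_i\chi=X_i\Theta&=\Phi_\chi X_i\chi+\Phi_S\cdot X_iS+\Phi_\psi X_i\psi+O(C\eps e^{-\la\tau}),\label{dth}\\
\pa_\tau\Phi&=\Phi_\chi\Phi+O(C\eps e^{-\la\tau}).\notag
\end{align}
The coefficient $\Phi_\chi$ need not be small or of one sign, but it cancels in the derivative of $X_i\chi/\Phi$:
\begin{equation*}
\Big|\pa_\tau\frac{X_i\chi}\Phi\Big|\leq C_0\big(|\na S|+|\na\psi|\big)+C\eps e^{-\la\tau}(1+|\na\chi|)\leq C_0L+C\eps .
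\end{equation*}
For $\eps$ small in terms of $L$ and $D$, it follows that $|\na\chi|\leq C_0L(1+\tau)$. By \eqref{dth} and $K=Z^{-1}S+\frac13\Theta\,\Id$, the same bound holds for $|\na K|$.

\noindent\underline{{\it Step 4. Closing the estimates.}} By \eqref{interp}, \eqref{dec} and \eqref{c2},
\begin{equation*}
\|W\|_{C^1}\leq C\|W\|_{C^0}^{1/2}\|W\|_{C^2}^{1/2}\leq C\sqrt\eps .
\end{equation*}
This controls the gradients of $G$, $Y$ and $u$. Together with \eqref{cons} it controls the gradient of $r=\psi-\log\Gamma$. Also $|\na\tilde E|\leq C\eps$ by \eqref{dec}. Therefore
\begin{equation*}
\|\na U(\tau)\|_{C^0}\leq C_1L(1+\tau)+C\sqrt\eps,
\end{equation*}
where $C_1$ is independent of $D$. We may assume that $C_1$ exceeds the constant of the embedding $H^{m-1}\subset C^0$. Take $D=2(C_1L+1)\sup_{\tau\geq0}(1+\tau)e^{-\la\tau/2}$, and then take $\eps_0$ small.
\end{proof}

\subsection{Behavior at the singularity}\label{sec-lt}
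Suppose now that \eqref{aps1} and \eqref{aps2} hold with $T=\infty$ and $\eps\leq\eps_0$. By Lemma \ref{lem-alg},
\begin{equation*}
n=e^{\chi+r}\geq C_0^{-1}e^\tau,\qquad N=Z^{-1}e^{-\chi}\leq C_0e^{-\tau},\qquad\rho=\mu N^{-2}\geq C_0^{-1}e^{2\tau},
\end{equation*}
and $c|u|\leq\frac12$ by \eqref{eta}. This proves \eqref{bb}. The same lemma gives $k/\theta=K/\Theta\geq(2\la/R)\Id$ for $\tau\geq T_c$.

By \eqref{err}, $S$ and $\psi$ converge in $C^1$ at the rate $e^{-3\la\tau/2}$. Let $S_\infty$ be the limit of $e^{-\psi}S$. As $\sigma/n=\Gamma e^{-\psi}S$, the second estimate in \eqref{as1} follows from \eqref{dec}. The constraint \eqref{ham} can be written as
\begin{equation*}
\frac{\theta^2}{n^2}=\frac32\Big|\frac\sigma n\Big|^2+\frac{3\rho}{n^2}(1+\CN).
\end{equation*}
Since $\rho/n^2\geq C_0^{-1}$ and $k/\theta-\frac13\Id=(\sigma/n)(\theta/n)^{-1}$, we obtain \eqref{as2}.

By the Gauss and Codazzi equations, the electric part of the Weyl tensor relative to $e_0$ is
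\begin{equation}\label{weyl}
\tfrac13\theta\sigma+\big(\Ric(g)-\sigma^2-\tfrac12(\rho+p)u\otimes u\big)^{\rm TF},
\end{equation}
and the magnetic part is, up to sign, the symmetrized curl of $k$. After multiplication by $N^2$, both are bounded by $C_0(|\Sigma|+|E||\na U|+|W|)$. The norms defined by $e_0$ and by $\bu$ are comparable because $|u|\leq1$. Also $N^2\rho$ is comparable with $1$, and $Z$ with $\sqrt\rho/n$. Hence \eqref{dec}, \eqref{aps2} and \eqref{cons} give
\begin{equation}\label{W}
\CW\leq C\big(\|S(0)\|_{C^0}+\eps\big)\frac n{\sqrt\rho},
\end{equation}
which completes the proof of \eqref{as1}.

Finally, the frame $e^{-\chi/3}e_I$ is orthonormal for $e^{2\chi/3}g$ and satisfies $\pa_\tau(e^{-\chi/3}e_I)=\Sigma_{IJ}e^{-\chi/3}e_J$. Since $\pa_\tau\chi\geq1$,
\begin{equation*}
\int_\tau^\infty|\Sigma|\,{\rm d}\tau'\leq C_0\int_{\tau-L_0}^\infty\frac{{\rm d}s}{Z(s)}=C_0\int_{e^{\tau-L_0}}^\infty\frac{{\rm d}n}{\sqrt{\rho(n)}}.
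\end{equation*}
If the last integral is finite, this frame and its dual converge uniformly. So does $r$, and therefore $n^{2/3}g$ converges uniformly to a Riemannian metric.

\subsection{Local existence}
We use the following standard facts about quasilinear symmetric hyperbolic systems on a closed manifold; see \cite{Ka} and \cite[Chapter 16]{Ta}. Smooth initial values in $\CO$ determine a unique maximal smooth solution of \eqref{sys} on an interval $[0,T_{\max})$. If $T_{\max}<\infty$, then either $U$ leaves every compact subset of $\CO$, or $\|\na U\|_{C^0}$ is unbounded. For $T<T_{\max}$, nearby initial values in $H^m$ give solutions on $[0,T]$, which depend continuously on them in $C([0,T];H^m)$.

It remains to pass from \eqref{sys} back to \eqref{ee}.

\begin{lemma}\label{lem-loc}
Consider data with $c|u|<\Gamma$, together with an orthonormal frame and a smooth function $\chi$. The corresponding maximal solution of \eqref{sys} consists of the reduced variables of a solution of \eqref{ee}, \eqref{gauge} on $[0,T_{\max})\times M$ with these data.
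\end{lemma}
\begin{proof}
First, the data have a smooth development near $M$. This is Choquet-Bruhat's local existence theorem \cite{CB}. We recall the argument to show that it does not need $c\leq1$. In the wave gauge relative to a fixed metric on $\R\times M$, Einstein's equations become quasilinear wave equations whose source contains no derivatives of $(n,\bu)$. Write Euler's equations in an orthonormal frame that depends algebraically on $\bg$. They take the form \eqref{eu}, which is symmetric hyperbolic for $c|u|<\Gamma$ and contains no second derivatives of $\bg$. We thus have a symmetric hyperbolic system for $(\bg,\pa\bg,n,u)$. Along its solution the energy-momentum tensor is divergence free. By the Bianchi identity the gauge vector solves a homogeneous linear wave equation. Its Cauchy data vanish by the usual choice of initial values and by \eqref{con}, so it is zero.

Second, we construct the gauge in this development. For a time function $\tau$, let $N=(-\bg(\bD\tau,\bD\tau))^{-1/2}$ and $e_0=-N\bD\tau$, and define $\chi$ by $\varrho(\chi)=N^{-2}$. Then
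\begin{equation*}
\bD^2\tau(e_0,e_0)=-N^{-1}e_0\log N=N^{-1}f\,e_0\chi,\qquad\bD^2\tau(e_I,e_I)=N^{-1}\theta .
\end{equation*}
So the condition $e_0\chi=\theta$ is equivalent to
\begin{equation*}
\big(f(\bg^{\mu\nu}+e_0^\mu e_0^\nu)-e_0^\mu e_0^\nu\big)\bD_\mu\bD_\nu\tau=0 .
\end{equation*}
As $f>0$, this is a scalar quasilinear wave equation, and $M$ is spacelike for it. Solve it near $M$ with $\tau=0$ and $e_0\tau=\varrho(\chi)^{1/2}$ on $M$. Transporting the points of $M$ along $e_0$, and Fermi propagating the frame, we obtain \eqref{gauge} for a short time. The resulting reduced variables solve \eqref{sys}, and so they agree with $U$ by uniqueness.

Now $U$ defines $N$, $e_I=N^{-1}E_I$, $\bg$, $n$ and $\bu$ on all of $[0,T_{\max})\times M$. Indeed, $E$ stays invertible by the linear equation \eqref{rE}. Let $T$ be the supremum of the times up to which these fields solve \eqref{ee}, \eqref{gauge} and have $U$ as their reduced variables. We have shown that $T>0$. If $T<T_{\max}$, these identities hold at time $T$ by continuity, so the fields induce data on that slice. Applying the two preceding steps to those data contradicts the definition of $T$.
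\end{proof}

\begin{proof}[The proof of Theorem \ref{thm1}]
We prove the conclusions, together with \eqref{W}, for all data satisfying \eqref{id} with $\eps\leq\eps_0$. At $\tau=0$ we have $|E|+|G|+|A|+|r|\leq C\eps$. Then $|u|\leq C\eps$ by \eqref{mom}, and $|\CH-1|\leq C\eps$ by \eqref{ham}. After decreasing $\eps_0$, the bounds \eqref{aps1} and \eqref{aps2} therefore hold strictly at $\tau=0$, and Lemma \ref{lem-loc} applies.

Let $T\in(0,T_{\max}]$ be maximal such that these bounds hold on $[0,T)$, and suppose $T<\infty$. Since $1\leq\pa_\tau\chi\leq R$, the solution stays in a compact subset of $\CU\subset\CO$, and its gradient is bounded. Hence $T<T_{\max}$. By Proposition \ref{pro-pt} the bounds are strict at time $T$, so they persist beyond $T$. This contradiction shows that $T=\infty$, and Subsection \ref{sec-lt} gives all the assertions.
\end{proof}

\section{Stability of the homogeneous solutions}\label{sec-fr}
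Homogeneous solutions enter the regime \eqref{id} by themselves. We combine this fact with continuous dependence on a finite time interval.

\begin{proof}[The proof of Theorem \ref{thm2}]
We take $\chi=\log n$ initially. For perturbed data, the frame is obtained from that of the homogeneous data by the Gram--Schmidt process. The reduced variables then depend continuously in $H^m$ on the data in $H^{m+1}$. Written for $E$ instead of $\tilde E$, the reduced system is autonomous, so Section \ref{sec-bb} can be applied from any initial time.

\noindent\underline{{\it Step 1. Friedmann solutions.}} In the gauge \eqref{gauge}, the Friedmann solution has $\chi=\log n$ constant on each slice, and
\begin{equation*}
S=0,\quad r=0,\quad u=A=0,\qquad e_I=e^{(\chi-\chi(0))/3}e_I(0),\qquad\Theta^2=3-\frac{3R_g}{2\rho}.
\end{equation*}
Here $R_g$ is a constant multiple of $n^{2/3}$. As $p\geq0$, the ratio $\rho/n$ is nondecreasing in $n$, so $|R_g|/\rho$ decreases to zero as $n$ increases. Thus $\Theta$ stays between $\Theta(0)$ and $\sqrt3$, the solution exists for all $\tau\geq0$, and $\chi\to\infty$. The functions $ZE$ and $ZG$ are $O(e^{-2\chi/3})$ in every $C^j$. Since $b>0$, the same holds for $E$, $G$ and $Y$.

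Choose $b_0\in(0,b)$, $L_0=1+|\chi(0)|$ and $L=1+\sup|K|$, and let $m$ and $\eps_0$ be as in Section \ref{sec-bb}. Given $\eps\in(0,\eps_0]$, there is a time $\tau_1$ at which the Friedmann solution satisfies \eqref{id} with strict inequalities. By continuous dependence and Lemma \ref{lem-loc}, all sufficiently close data generate solutions on $[0,\tau_1]$ that satisfy \eqref{id} and $|S|\leq\eps$ at time $\tau_1$. We can also arrange that $\CW\leq\delta$ on $[0,\tau_1]\times M$, because $\CW$ is a continuous function of $(\tau,U,\na U)$ and vanishes for the Friedmann solution.

Section \ref{sec-bb} continues these solutions to $\tau=\infty$, with the conclusions of Theorem \ref{thm1}. For $\tau\geq\tau_1$, estimate \eqref{W} gives $\CW\leq C\eps n/\sqrt\rho\leq C\eps$, where $C$ is independent of $\eps$ and $\tau_1$. Choosing $\eps$ with $C\eps\leq\delta$ at the outset proves the bound in (i). If $b=\infty$, then $n/\sqrt\rho\to0$ uniformly, and so does $\CW$.

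\noindent\underline{{\it Step 2. Bianchi I solutions.}} Use translation invariant frames on $\T^3$. The constraints force $u=0$, and the equations of Lemma \ref{lem-red} are solved by
\begin{equation}\label{b1}
G=0,\quad Y=u=0,\quad r=0,\qquad S=S(0),\qquad\CH=1 .
\end{equation}
Under the hypothesis of (iii), choose $b_0\in(q(S),b)$ and $L_0=1+|S|+|\chi(0)|$. By Lemma \ref{lem-alg}, $K$ is bounded, so the solution is global, and $K_1\geq2\la$ for large $\tau$. By \eqref{eh}, $ZE$ and $E$ tend to zero. Thus \eqref{id} holds with strict inequalities at some time $\tau_1$, for $L=1+\sup|K|$ and $\eps=\eps_0$. The argument of Step 1 now proves (iii).

\noindent\underline{{\it Step 3. Instability.}} Keep the flat metric and the density of the Friedmann data. For a small $\zeta>0$, prescribe
\begin{equation}\label{pert}
u=0,\qquad\sigma=\zeta n\,{\rm diag}(1,-1,0),\qquad\theta=\big(3\rho+3\zeta^2n^2\big)^{1/2}.
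\end{equation}
These data satisfy \eqref{con} and converge in $C^\infty$ to the Friedmann data as $\zeta\to0$. Formula \eqref{b1} is valid for every $b$, and it shows that \eqref{pert} persists in time. In terms of $s=\log n$, the solution is
\begin{equation*}
\bg=-\theta^{-2}ds^2+\sum_Ia_I(s)^2(dx^I)^2,\qquad\frac{d}{ds}\log(a_1,a_2,a_3)=-\frac13(1,1,1)-\frac{\zeta n}\theta(1,-1,0),
\end{equation*}
and it is defined for all large $s$. The $33$-component of \eqref{weyl} equals $\frac23\zeta^2n^2$. Hence
\begin{equation*}
\limsup_{s\to\infty}\CW\geq\frac23\zeta^2\limsup_{n\to\infty}\frac{n^2}{\rho(n)},
\end{equation*}
which is positive if $b<\infty$ and infinite if $b=0$. This proves (ii).
\end{proof}

\section{Appendix}\label{ad}
We begin with the bounds on the coefficients that follow from the equation of state.

\begin{lemma}\label{lem-eos}
Assume \eqref{eos} and let $s_0\in\R$. The functions $w$, $f^{\pm1}$, $c^{\pm2}$ and all their derivatives are bounded on $[s_0,\infty)$. The functions $\mu^{\pm1}$ and all their derivatives are bounded on $\{\chi\geq s_0,\ |r|\leq1\}$.
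\end{lemma}
\begin{proof}
For $c^{\pm2}$ this follows from \eqref{eos} and smoothness. Integrating $dp/d\rho=c^2$ shows that $w\geq0$ is bounded. The identity $w'=(1+w)(c^2-w)$ then bounds all derivatives of $w$ by induction. It remains to note that $f\geq\frac12$ and $\mu=\exp\int_\chi^{\chi+r}(1+w(s))\,{\rm d}s$.
\end{proof}

In the next lemma, $P*Q$ denotes a bilinear expression whose coefficients are polynomials in $f^{\pm1}$ and $f'$. The symbols $\ell_0,\ell_I$ denote linear expressions whose coefficients are polynomials in $f^{-1}$ and $c^{-2}$ and are smooth in $u$.

\begin{lemma}\label{lem-red}
A solution of \eqref{ee} in the gauge \eqref{gauge} satisfies
\begin{align}
\pa_\tau\chi&=\Theta,\qquad\pa_\tau E_I=K_{IJ}E_J-f\Theta E_I,\label{rE}\\
\pa_\tau K_{IJ}&=E_CG_{(IJ)C}-E_{(I}Y_{J)}+(1-f)\Theta K_{IJ}-\tfrac12\mu(1-w)\delta_{IJ}\notag\\
&\qquad-\mu(1+w)u_Iu_J+(G,A)*(G,A),\label{rK}\\
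\pa_\tau G_{IJB}&=E_BK_{IJ}-E_JK_{IB}+K*G,\label{rG}\\
\pa_\tau Y_J&=-fE_CK_{CJ}+(1+f)\mu(1+w)\Gamma u_J+K*(G,A),\label{rY}
\end{align}
and, with $\Pi_{IJ}=\delta_{IJ}-\Gamma^{-2}u_Iu_J$,
\begin{equation}\label{rF}
\left\{\begin{array}{l}
(\Gamma\pa_\tau+u_CE_C)r+\Gamma^{-1}u_J\pa_\tau u_J+E_Ju_J=\ell_0(K,G,A),\\[1mm]
c^{-2}\Pi_{IJ}(\Gamma\pa_\tau+u_CE_C)u_J+\Gamma^{-1}u_I\pa_\tau r+E_Ir=\ell_I(K,G,A).
\end{array}\right.
\end{equation}
After the substitutions $A_J=Y_J-G_{CJC}$ and $E=e^{-\la\tau}\tilde E$, these equations form a system \eqref{sys} that is symmetric hyperbolic in $\CO$. In addition, the solution satisfies
\begin{align}
\CH&=\mu+\mu(1+w)|u|^2-E_CG_{IIC}+(G,A)*(G,A),\label{ham}\\
\mu(1+w)\Gamma u_J&=E_CK_{CJ}-E_J\Theta+K*(G,A),\label{mom}\\
\pa_\tau(e^r\Gamma)&=-E_I(e^ru_I)-e^ru_I(Y_I-f^{-1}A_I).\label{cont}
\end{align}
\end{lemma}
\begin{proof}
Put $a_I=e_I\log N$. The connection is given by
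\begin{equation*}
\bD_{e_0}e_0=a_Ie_I,\quad\bD_{e_0}e_I=a_Ie_0,\quad\bD_{e_I}e_0=-k_{IJ}e_J,\quad\bD_{e_I}e_J=\gamma_{IJB}e_B-k_{IJ}e_0 .
\end{equation*}
We shall use that $\pa_\tau N=-f\Theta N$, and that $N^2e_Iv=E_I(Nv)-A_INv$ for any function $v$. Equations \eqref{rE} are immediate from \eqref{gauge}.

\noindent\underline{{\it Step 1. The gravitational equations.}} The Ricci tensor of $g$ is
\begin{equation*}
\Ric(g)_{IJ}=e_C\gamma_{IJC}-e_I\gamma_{CJC}+\gamma*\gamma .
\end{equation*}
In particular $R_g=2e_C\gamma_{IIC}+\gamma*\gamma$. Multiplying \eqref{con} by $N^2$ gives \eqref{ham} and \eqref{mom}. The evolution equation for the second fundamental form is
\begin{equation*}
e_0k_{IJ}=\theta k_{IJ}+\Ric(g)_{IJ}-N^{-1}({\rm Hess}_gN)_{IJ}-\Ric(\bg)_{IJ},
\end{equation*}
where $N^{-1}({\rm Hess}_gN)_{IJ}=e_Ia_J+a_Ia_J-\gamma_{IJC}a_C$. Insert \eqref{ee}, multiply by $N^2$ and symmetrize to obtain \eqref{rK}.

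Differentiating $[e_I,e_J]=\omega_{IJB}e_B$ and using $\pa_\tau e_I=K_{IJ}e_J$, we get
\begin{equation}\label{om}
\pa_\tau\omega_{IJB}=K_{IC}\omega_{CJB}+K_{JC}\omega_{ICB}-K_{BC}\omega_{IJC}+e_IK_{JB}-e_JK_{IB}.
\end{equation}
This implies \eqref{rG} by the formulas
\begin{equation}\label{koszul}
\omega_{IJB}=\gamma_{IJB}-\gamma_{JIB},\qquad2\gamma_{IJB}=\omega_{IJB}-\omega_{JBI}+\omega_{BIJ}.
\end{equation}
Since $E_Jf=-(f'/f)A_J$, we also have
\begin{equation*}
\pa_\tau A_J=K_{JC}A_C-f\Theta A_J-E_J(f\Theta)=-fE_J\Theta+K*A .
\end{equation*}
Adding the trace of \eqref{rG} yields
\begin{equation*}
\pa_\tau Y_J=-fE_CK_{CJ}+(1+f)(E_CK_{CJ}-E_J\Theta)+K*(G,A),
\end{equation*}
and \eqref{rY} follows from \eqref{mom}.

\noindent\underline{{\it Step 2. The fluid equations.}} We have $\dv e_0=-\theta$ and $\dv e_I=\gamma_{CIC}+a_I$. Multiplying $\dv(n\bu)=0$ by $Ne^{-\chi}$ therefore gives \eqref{cont}. With $s=\log n$ one has $dp=(\rho+p)c^2ds$, so Euler's equations are
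\begin{equation*}
\bu(s)+\dv\bu=0,\qquad\bD_\bu\bu+c^2\big(\bD s+\bu(s)\bu\big)=0 .
\end{equation*}
The second equation is orthogonal to $\bu$, and so is equivalent to its three spatial components. Multiply these by $c^{-2}\Pi_{IJ}$ and use $\Pi_{IJ}u_J=\Gamma^{-2}u_I$. Up to terms linear in the connection coefficients, the result is
\begin{equation}\label{eu}
\bu(s)+\Gamma^{-1}u_Je_0u_J+e_Ju_J=0,\qquad c^{-2}\Pi_{IJ}\bu(u_J)+\Gamma^{-1}u_Ie_0s+e_Is=0 .
\end{equation}
Now multiply by $N$ and insert $s=\chi+r$, $\pa_\tau\chi=\Theta$ and $E_I\chi=-A_I/f$. This gives \eqref{rF}.

\noindent\underline{{\it Step 3. Symmetry.}} The principal part is block diagonal, with blocks $(\chi,E)$, $(K,G,Y)$ and $(r,u)$. The first block contains no spatial derivatives. In the second, $K$ is symmetric and $G$ is antisymmetric in its last two indices. Use the inner product $K\cdot K'+\frac12G\cdot G'+f^{-1}Y\cdot Y'$. The coefficient of $E_C$ in \eqref{rK}--\eqref{rY} then corresponds to the symmetric bilinear form
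\begin{equation*}
K'_{IJ}G_{IJC}+K_{IJ}G'_{IJC}-K'_{CJ}Y_J-K_{CJ}Y'_J .
\end{equation*}
The third block \eqref{rF} is symmetric as written. Since $\Pi\geq\Gamma^{-2}\Id$, the quadratic form of its coefficient of $\pa_\tau$ at $(\xi,v)\in\R\times\R^3$ is at least
\begin{equation*}
\Gamma^{-1}\big(\Gamma^2\xi^2-2|u||\xi||v|+c^{-2}|v|^2\big).
\end{equation*}
This is positive definite when $c|u|<\Gamma$, and it is at least $(2\Gamma)^{-1}(\xi^2+c^{-2}|v|^2)$ when $c|u|\leq\frac12$. Finally, spatial derivatives occur only through $E_I=e^{-\la\tau}\tilde E_I^iX_i$, which accounts for the factor $e^{-\la\tau}$ in \eqref{sys}.
\end{proof}

The last lemma recalls two standard Gagliardo--Nirenberg inequalities; see \cite[Chapter 13]{Ta}.

\begin{lemma}
For a smooth vector valued function $v$ on $M$, words $\beta_1,\dots,\beta_l$ and an integer $j\geq1$,
\begin{gather}
\big\||X^{\beta_1}v|\cdots|X^{\beta_l}v|\big\|_{L^2}\leq C\|v\|_{C^0}^{l-1}\|v\|_{H^{|\beta_1|+\dots+|\beta_l|}},\label{moser}\\
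\|v\|_{C^1}\leq C\|v\|_{C^0}^{1-1/j}\|v\|_{C^j}^{1/j},\label{interp}
\end{gather}
with constants independent of $v$.
\end{lemma}

\end{document}
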